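\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Isospectral closed analytic surfaces in Euclidean three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed real-analytic surface embedded in $\R^3$ is not determined up to isometry by its Laplace spectrum. There is a counterexample of genus $15$, and there are arbitrarily large finite isospectral families. The heat semigroups of these surfaces are intertwined by transplantation. To realize the intertwining in $\R^3$ we construct an analytic metric on a closed surface for which several prescribed finite covers all have analytic isometric embeddings. The main tool is that the equations for mutually isometric immersions, with the metric among the unknowns, can generically be inverted to first order by a differential operator. We also find that every finite group acts freely and isometrically on some closed analytic surface in $\R^3$.
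\end{abstract}
\maketitle

\section{Introduction}

In 1882 Schuster asked whether the shape of a bell can be found from its sound, see \cite{Z2}. We take a bell to be a closed connected surface $M\subset\R^3$, and its sound to be the spectrum
\[
0=\lambda_0<\lambda_1\le\lambda_2\le\cdots
\]
of the Laplace--Beltrami operator of the induced metric. Real analyticity is a standard hypothesis in uniqueness theorems for such problems \cite{Z2}. For instance, Zelditch \cite{Z1} proved that isospectral simple analytic surfaces of revolution are isometric. This leads to the question of whether the spectrum determines a closed analytic surface in $\R^3$ up to isometry.

Abstract isospectral surfaces were found by Vign\'eras \cite{Vi}, Sunada \cite{S}, Buser \cite{Bu}, and Brooks and Tse \cite{BT}. Euclidean examples include Buser's piecewise flat paper models \cite{Bu}, the polygons of Gordon, Webb and Wolpert \cite{GWW} and, for the Steklov problem, the plane domains of Hu, Shi and Tang \cite{HST}. The obstacle to closed analytic examples is rigidity. The two surfaces of a Sunada pair are locally isometric, so one needs many different realizations in $\R^3$ of a single metric. In the $C^\infty$ category one can reflect a bump in a planar region, and Ghomi et al.~\cite{GQRZ} have recently found isometric noncongruent tight surfaces. In the analytic category even the existence of two isometric noncongruent closed surfaces was a long-standing problem of Cohn-Vossen and Berger. It was solved, with a pair of immersed tori, by Bobenko, Hoffmann and Sageman-Furnas \cite{BHS}.

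We answer the question in the negative. Our method is to regard the common metric of $n$ isometric immersions as an unknown. The resulting system is underdetermined, and we prove that its generic solutions can be cut, pasted and approximated by analytic solutions. We then assemble a closed generic solution from slightly bent spherical caps.

The rest of this section contains an example and the definitions. The general results are stated in Section \ref{sec:main} and their applications in Section \ref{sec:app}. All proofs are given in Section \ref{sec:proofs}.

\subsection{A motivating example}\label{sec:ex}

We recall the transplantation method of \cite{S,Bu,Be}. Let $(S,g)$ be a closed surface whose fundamental group maps onto $\Gamma=\mathrm{GL}_3(\mathbb F_2)$. The actions of $\Gamma$ on the seven points and the seven lines of the Fano plane define two connected covers $M_1,M_2$ of $S$. They are not isomorphic, because the stabilizer of a point fixes no line. Given a function on $M_1$, sum it in each fibre over the three points of each line. This defines $\Lambda:L^2(M_1)\to L^2(M_2)$. Locally $\Lambda$ is a sum of pull-backs by isometries, so
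\begin{equation}\label{eq:int}
e^{t\Delta_{M_2}}\Lambda=\Lambda e^{t\Delta_{M_1}},\qquad t\ge0.
\end{equation}
In each fibre $\Lambda^*\Lambda$ is twice the identity plus the all-ones matrix. Hence $\Lambda$ is invertible, and $M_1,M_2$ are isospectral for every $g$. Our task is to choose an analytic $g$ for which both covers embed isometrically. Over a small disc of $S$ this amounts to fourteen mutually isometric pieces of surface.

\subsection{Preliminaries}

Analytic means real-analytic, and an analytic function on a compact set is one that extends analytically to a neighbourhood. Fix $n\ge2$.

\begin{definition}
A \emph{family} on a surface is a tuple $U=(g;X_1,\dots,X_n)$, formed by a smooth metric and smooth maps into $\R^3$, such that
\[
\Phi(U):=(dX_j\cdot dX_j-g)_{j=1}^n=0.
\]
If $\pi:M\to S$ is an $n$-sheeted cover, possibly disconnected, a \emph{family over $S$} is a metric $g$ on $S$ together with an isometric immersion of $(M,\pi^*g)$. Locally this is a family, up to the numbering of the sheets.
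\end{definition}

In a chart $(x,y)$ put $h_{j,\alpha\beta}=\det(\partial_xX_j,\partial_yX_j,\partial_\alpha\partial_\beta X_j)$. This is $\sqrt{\det g}$ times the second fundamental form $\II_j$. The chart is \emph{admissible} if $h_{j,yy}\neq0$ for all $j$. The Gauss equation $\det h_j=K(\det g)^2$ then determines $h_{j,xx}$, and the Codazzi equations determine $\partial_xh_{j,xy}$ and $\partial_xh_{j,yy}$. All derivatives of $g$ and $h_j$ are therefore rational functions of the \emph{free variables}
\[
\partial_x^k\partial_y^lg_{\alpha\beta},\qquad \partial_y^lh_{j,xy},\qquad\partial_y^lh_{j,yy}.
\]
By the Cauchy--Kovalevskaya theorem, any finite number of these can be prescribed at a point, subject to $g>0$ and $h_{j,yy}\ne0$. Let $\cR$ be the real polynomial ring in the free variables, with $\det g$ and the $h_{j,yy}$ inverted. It carries commuting derivations $\partial_x,\partial_y$.

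A \emph{stress} of a family is a tuple of symmetric tensor densities $\sigma_j$ with $\partial_\alpha(\sigma_j^{\alpha\beta}\partial_\beta X_j)=0$ and $\sum_j\sigma_j=0$. This system is the formal adjoint of the linearization of $\Phi$. In components it reads
\begin{equation}\label{eq:stress}
\partial_\beta\sigma_j^{\alpha\beta}+\Gamma^\alpha_{\beta\gamma}\sigma_j^{\beta\gamma}=0,\qquad h_{j,\alpha\beta}\sigma_j^{\alpha\beta}=0,\qquad\sum_j\sigma_j=0.
\end{equation}
Let $\cN$ be the left module over the ring of differential operators $\cR\langle\partial_x,\partial_y\rangle$ with the $3n$ generators $\sigma_j^{\alpha\beta}$ and the relations \eqref{eq:stress}. Let $\cJ$ be the ideal of those $p\in\cR$ that annihilate every generator.

\begin{definition}
A family is \emph{regular} at $z$ if, in some admissible chart, some $p\in\cJ$ is nonzero at $z$. It is \emph{separated} at $z$ if no two of the forms $h_j(z)$ have a common nonzero complex null vector.
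\end{definition}

Both conditions are open. Neither changes when the sheets are renumbered, or moved separately by isometries of $\R^3$.

\section{Main Results}\label{sec:main}

\subsection{Regular families}

Our first result, proved in Section \ref{sec:pfprop}, says that regularity is generic and that it propagates.

\begin{proposition}\label{prop:reg}
\leavevmode
\begin{enumerate}
\item There are $p_1,p_2,p_3\in\cJ$ whose common zero set has codimension at least $3$ in the space of free variables.
\item An analytic, separated family on a connected surface that is regular at one point is regular everywhere.
\end{enumerate}
\end{proposition}

Regular families can be approximated and pasted in the following sense.

\begin{theorem}\label{thm:approx}
\leavevmode
\begin{enumerate}
\item Every smooth regular family over a closed orientable analytic surface is a $C^\infty$ limit of analytic regular families.
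\item Let $U$ be an analytic regular family on a compact annulus $A$. Let $U'$ be an analytic family sufficiently close to $U$, uniformly on a fixed complex neighbourhood of $A$. Then there is a smooth regular family on $A$ that equals $U$ near one boundary circle and $U'$ near the other. It tends to $U$ in $C^\infty$ as $U'\to U$.
\end{enumerate}
\end{theorem}

The proof is in Section \ref{sec:pfapprox}. The principle that generic underdetermined operators have differential right inverses, and that such inverses give local flexibility and analytic approximation, is due to Gromov \cite[Section 2.3]{Gr}. Our operator has a special form, so its genericity has to be proved, and this is the role of Proposition \ref{prop:reg}. The iteration we use follows Moser \cite{Mos} and Zehnder \cite{Ze}.

\subsection{Closed surfaces}

Let $\cG$ be a finite, connected, simple cubic graph. Replacing its vertices by pairs of pants and its edges by tubes gives a closed orientable surface $S(\cG)$, whose genus is the rank of the free group $\pi_1(\cG)$. A cover of $\cG$ induces a cover of $S(\cG)$.

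\begin{theorem}\label{thm:covers}
Let $\cG_1,\dots,\cG_m$ be finite connected covers of $\cG$, and let $M_1,\dots,M_m$ be the induced covers of $S=S(\cG)$. There is an analytic metric on $S$ whose lifts have the following properties.
\begin{enumerate}
\item Every $M_i$ has an analytic isometric embedding into $\R^3$, and these embeddings are among the sheets of a regular family over $S$.
\item $M_i$ and $M_k$ are isometric only if $\cG_i$ and $\cG_k$ are isomorphic covers.
\end{enumerate}
\end{theorem}

This is proved in Section \ref{sec:pfcovers}. The sheets are distinguished by nonlinear versions of Liebmann's infinitesimal sliding bendings of spherical caps \cite{L}. The arrangement of nearly round pieces joined by small necks is reminiscent of Kapouleas' construction \cite{K}, although the equations are different.

\section{Applications}\label{sec:app}

\subsection{Isospectral surfaces}

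\begin{theorem}\label{thm:iso}
For every $m\ge2$ there are $m$ closed, connected, analytic surfaces embedded in $\R^3$ that have the same Laplace spectrum, with multiplicities, and are pairwise non-isometric. For $m=2$ they can be taken of genus $15$.
\end{theorem}

The proof is in Section \ref{sec:pfapp}, and we add two remarks. First, we have not tried to minimize the genus, and the theorem says nothing about spheres or convex surfaces. Second, the phenomenon is special to dimension two. A closed hypersurface of dimension at least three has a strictly convex open piece, which is rigid by the Beez--Killing theorem. By analytic continuation, two connected closed analytic embedded hypersurfaces of such a dimension that have a common Riemannian cover are congruent.

\subsection{Intrinsic symmetries}

Few finite groups occur as groups of motions of $\R^3$. There is no such restriction on intrinsic symmetries.

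\begin{theorem}\label{thm:group}
Every finite group acts freely and isometrically on a closed connected analytic surface embedded in $\R^3$, in such a way that no nontrivial element agrees on an open set with an isometry of $\R^3$.
\end{theorem}

This is also proved in Section \ref{sec:pfapp}.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

We use two classical results on analytic equations.

\begin{itemize}
\item[(M)] A $C^{4,1/2}$ solution of an analytic second order elliptic system is analytic, with locally uniform interior bounds. It is analytic up to an analytic boundary if it satisfies analytic boundary conditions of order at most two whose linearization is complementing. See \cite[Chapter 6]{Mo} and \cite{F}.
\item[(N)] Consider $\partial_tV=F(t,V)$ in a decreasing scale of Banach spaces indexed by $r\le r_0$. Suppose that, on a ball of fixed radius about the initial datum, $F$ is continuous and maps level $r$ to level $r'<r$ with size and Lipschitz constant at most $C/(r-r')$. Then there is a unique solution at level $r$ for $|t|<c(r_0-r)$, where $c$ depends only on $C$ and the radius \cite{N}. The solution depends continuously on the datum, and smoothly on smooth parameters when $F$ is holomorphic in $V$.
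\end{itemize}

Let $F_k\subset\cN$ be the $\cR$-span of the derivatives of order at most $k$ of the generators. The principal symbol of \eqref{eq:stress} at a covector $\xi\ne0$ is the linear system
\[
\sigma_j\xi=0,\qquad h_{j,\alpha\beta}\sigma_j^{\alpha\beta}=0,\qquad\sum_j\sigma_j=0.
\]
Over any field the first equation gives $\sigma_j=c_j\,v\otimes v$ with $v=(\xi_2,-\xi_1)$. So there is a nonzero solution exactly when $h_j(v,v)=0$ for two values of $j$. We then call $\xi$ \emph{characteristic}. The maximal minors of the symbol are homogeneous polynomials $P(\xi)$ whose common nonzero roots are the characteristic covectors. By Cramer's rule, for every generator $\sigma$,
\begin{equation}\label{eq:minor}
P(\partial)\sigma\in F_{r-1},\qquad r=\deg P.
\end{equation}
Write $E_z$ for the space of formal power series solutions of \eqref{eq:stress} at $z$.

\begin{lemma}\label{lem:sep}
Consider a separated family on a disc in an admissible chart.
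\begin{enumerate}
\item The family is regular at $z$ if and only if $E_z=0$.
\item $\dim E_z$ is finite, and upper semicontinuous in $z$ and in the family. If it is constant, every element of $E_z$ is the Taylor series of a unique stress on the disc.
\item Distributional stresses are smooth. If the family is analytic, then $\dim E_z$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta\in\cR$ be the product of the resultants of the pairs $h_i,h_j$. Over $\cR[1/\Theta]$ there are no characteristic covectors, so the minors generate an ideal containing a power of $(\xi_1,\xi_2)$. By \eqref{eq:minor}, $\cN[1/\Theta]$ is generated over $\cR[1/\Theta]$ by a finite vector $e$, consisting of the $\sigma_j^{\alpha\beta}$ and their derivatives up to some order. The space $E_z$ is the dual of $\cN/\mathfrak m\cN$, where $\mathfrak m\subset\cR$ is the kernel of evaluation at $z$. If it vanishes, Nakayama's lemma gives an element of $\cJ\setminus\mathfrak m$. Conversely, if $p\in\cJ$ and $p(z)\ne0$ in some chart, then $p\sigma=0$ forces every formal solution to vanish. This proves (1).

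Write $\partial_\alpha e=A_\alpha e$ with matrices over $\cR[1/\Theta]$. Then $E_z$ is the common kernel of the rows $c(z)$, where $c$ runs over the linear relations $ce=0$. This gives semicontinuity. If $c$ is a relation, so is $\partial_\alpha c+cA_\alpha$, and the rows of the curvature of $d-A$ are relations too. Hence, when the dimension is constant, $E$ is a subbundle on which $d-A$ restricts to a flat connection. Its parallel sections are the stresses, which proves (2).

Distributional stresses also satisfy $\partial_\alpha e=A_\alpha e$, so they are smooth. If $A$ is analytic, integration along rays from $z$ shows that each formal solution is the Taylor series of an analytic function on the whole disc. That function is a stress, and $e$ vanishes nowhere unless it vanishes identically. This proves (3).
\end{proof}

The next lemma is an elementary relative of the involutivity of characteristic varieties \cite{Ga}.

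\begin{lemma}\label{lem:char}
Let $\p$ be a prime of $\cR$ that is minimal over $\cJ$, and let $q\in\p$. Then $dq=(\partial_xq,\partial_yq)$ is zero or characteristic modulo $\p$.
\end{lemma}

\begin{proof}
Otherwise $P(dq)\notin\p$ for some minor $P$, of degree $r$. By minimality of $\p$ there are $u\notin\p$ and $k\ge1$ with $(uq)^k\in\cJ$. Since $d(uq)\equiv u\,dq$, we may assume $q^k\in\cJ$. Choose $q\in\p$ with $P(dq)\notin\p$ so that $k$ is as small as possible.

The Leibniz rule gives $q^{k+l}F_l=0$, so $q^{k+r-1}P(\partial)\sigma=0$ by \eqref{eq:minor}. Now
\[
q^{k+r-1}P(\partial)=\sum_{l=0}^r\binom{k+r-1}{l}\big((\operatorname{ad}q)^lP(\partial)\big)\,q^{k+r-1-l}.
\]
The terms with $l<r$ annihilate $\sigma$, and $(\operatorname{ad}q)^rP(\partial)=(-1)^rr!\,P(dq)$. Thus $P(dq)q^{k-1}\in\cJ$. If $k=1$ this contradicts $P(dq)\notin\p$. If $k>1$, then $q_1=P(dq)q$ satisfies $q_1^{k-1}\in\cJ$ and $P(dq_1)\equiv P(dq)^{r+1}\not\equiv0$, which contradicts the choice of $k$.
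\end{proof}

\subsection{Proof of Proposition \ref{prop:reg}}\label{sec:pfprop}

Part (2) follows from Lemma \ref{lem:sep}(1) and (3). We prove (1) in two steps.

\smallskip\noindent\emph{Step 1: $\cJ\neq0$.} Take $g=dx^2+dy^2$ near the origin. Given a smooth function $\mu_j$, define $t_j(x,y)$ by $y=\mu_j(t_j)x+t_j$, and put
\[
h_j=(1+x\mu_j'(t_j))\,dt_j^2 .
\]
This is the Hessian of a function with gradient $(-\int^{t_j}\mu_j,\;t_j)$, and it has rank one. So it is the second fundamental form of a developable surface, whose rulings are the lines $t_j=\mathrm{const}$. If the slopes $\mu_j(0)$ are distinct, the family is separated near the origin. Among all such families and their separated points, choose one that minimizes $\dim E_z$. By Lemma \ref{lem:sep}(2) the dimension is constant on a small disc $V$ about $z$, and it keeps the same value there when the $\mu_j$ are slightly perturbed.

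Let $\sigma$ be a stress on $V$ and let $z'\in V$. Replace $\mu_n$ by $\mu_n+\eps\chi$, where $\chi$ is a narrow bump equal to $1$ at $t_n(z')$. The family changes only in a thin strip of rulings. The restriction of $\sigma$ to one side of the strip extends to a stress $\sigma^\eps$ of the new family on $V$.

For $j<n$ write $\sigma_j^\eps-\sigma_j=\cof\nabla^2\varphi$, with $\varphi=0$ on that side. The second equation in \eqref{eq:stress} says that $\varphi$ is affine on the rulings of the $j$th sheet. These cross the strip transversally, so $\varphi=0$ near $z'$. The third equation now gives $\sigma_n^\eps(z')=\sigma_n(z')$. Therefore the quadratic form $\sigma_n(z')$ vanishes on the conormal of the new ruling through $z'$, for every small $\eps$. These conormals fill an interval of directions, so $\sigma_n(z')=0$. The same argument applies to every sheet. Hence $E_z=0$, and $\cJ\ne0$ by Lemma \ref{lem:sep}(1).

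\smallskip\noindent\emph{Step 2: every prime $\p$ minimal over $\cJ$ has infinite height.} It suffices to find a sequence of relations in $\p$ that can be solved successively for new variables. The classes of $dq$, $q\in\p$, form a module over $\cR/\p$, and there are only finitely many characteristic lines. By Lemma \ref{lem:char}, the module has rank $0$ or $1$.

If the rank is $0$, then $\p$ is stable under $\partial_y$. Take a nonzero polynomial $q\in\p$ of least degree, and a variable $v$ of highest $y$-order occurring in it. Then $\partial q/\partial v\notin\p$, and the relations $\partial_y^kq\in\p$ can be solved successively for $\partial_y^kv$.

If the rank is $1$, there is a common null direction $(1,\mu)$ of two forms $h_i,h_j$ modulo $\p$ such that $Z=\partial_x+\mu\partial_y$ preserves $\p$ after localization. This holds for any lift of $\mu$. There are two cases.

If $K\in\p$, take $\mu=-h_{i,xy}/h_{i,yy}$. The element $Z^kK\in\p$ equals $-\partial_x^{k+2}g_{yy}/(2\det g)$ plus terms free of $\partial_x^lg_{yy}$ for $l\ge k+2$. These are the required relations.

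If $K\notin\p$, adjoin $1/K$ and $\sqrt{-K}$, and choose a prime $\p'$ over $\p$. The extension is unramified, so $Z$ preserves $\p'$. The two null slopes $\mu_l^\pm$ of each $h_l$, with their $y$-derivatives, can replace the free variables coming from $h_l$. In these Riemann invariants the Codazzi equations take the classical form of Rozhdestvenskii and Poznyak, see \cite{HH}:
\[
\partial_x\mu_l^\pm+\mu_l^\mp\partial_y\mu_l^\pm=\text{a function of $\mu_l^+$, $\mu_l^-$ and the jet of $g$}.
\]
With a suitable choice of signs we may take $\mu=\mu_i^+$, and $\mu_i^+-\mu_j^\pm\in\p'$. Then $Z^k(\mu_i^+-\mu_j^\pm)\in\p'$ equals $(\mu_i^+-\mu_i^-)^k\partial_y^k\mu_i^+$ plus terms free of $\partial_y^l\mu_i^+$ for $l\ge k$. The coefficient is a unit, so Step 2 is complete.

Thus no prime of height at most two contains $\cJ$. Choose $0\ne p_1\in\cJ$. By prime avoidance, choose $p_2\in\cJ$ outside the finitely many minimal primes of $(p_1)$, and then $p_3\in\cJ$ outside those of $(p_1,p_2)$. These have the required property. \qed

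\subsection{Proof of Theorem \ref{thm:approx}}\label{sec:pfapprox}

For $p\in\cJ$ the relation $p\sigma=0$ means that $p\sigma$ is obtained by applying a differential operator to the left sides of \eqref{eq:stress}. These are linear combinations of the components of $\Phi'(U)^*\sigma$. The Gauss formula and the Gauss--Codazzi equations follow algebraically from $\Phi(U)=0$ and its derivatives. So for an arbitrary tuple $U$ the same identity holds modulo the ideal generated by $\Phi(U)$ and its derivatives. Taking adjoints, we get
\[
\Phi'(U)\cM_pf=pf+\mathcal B_p(\Phi(U),f).
\]
Here $\cM_p$ is a linear and $\mathcal B_p$ a bilinear differential operator. Their coefficients are polynomials in the jet of $U$, in $1/\det g$ and in the $1/h_{j,yy}$.

Regularity at a point involves only a finite jet of the chart. By compactness, the regularity of the given family is therefore witnessed by finitely many $p$ and finitely many charts, each formed by two globally defined analytic functions. Compose each identity on the right with multiplication by a high power of $\det g$, of $\prod_jh_{j,yy}$ and of the Jacobian of the chart, so as to clear all denominators. Do this for every numbering of the sheets, and index the results by $\nu$. Then $\Pi=\sum p_\nu^2$ is globally defined and is positive on the given family. The operator $\cM f=\sum\cM_\nu(p_\nu f/\Pi)$ is globally defined too, and
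\[
\Phi'(U)\cM f=f+\mathcal B(\Phi(U),f).
\]

Fix a finite cover by closed analytic coordinate patches. For $s\in\{1,2\}$ let $\|f\|_r$ be the maximum over the patches of
\[
\sum_\alpha \frac{r^{|\alpha|}}{\alpha!^{\,s}}\sup|\partial^\alpha f|.
\]
These are algebra norms, and $\|\partial f\|_{r'}\le C(r-r')^{-s}\|f\|_r$ for $r/2\le r'<r\le1$. Suppose that $1/\Pi(U_0)$ and sufficiently many derivatives of $U_0$ have $\|\cdot\|_r$ at most $C_0$. Put
\[
U_{k+1}=U_k-\cM(U_k)\Phi(U_k),\qquad r_k=\tfrac r2(1+2^{-k}),\qquad e_k=\|\Phi(U_k)\|_{r_k}.
\]
Since $\Phi$ is quadratic, $\Phi(U_{k+1})$ is a quadratic differential expression in $\Phi(U_k)$. As long as the assumed bounds persist with $2C_0$, there are fixed $C,d$ such that
\[
e_{k+1}\le C(2^k/r)^de_k^2,
\]
and the relevant derivatives of $U_{k+1}-U_k$ have norm at most $C(2^k/r)^de_k$. If $e_0\le cr^d$, with $c$ small in terms of $C_0$, induction shows that the bounds do persist and that $e_k$ decays doubly exponentially. The limit $U_\infty$ is a family, and
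\begin{equation}\label{eq:newton}
\|U_\infty-U_0\|_{r/2}\le C'r^{-d}e_0 .
\end{equation}
All the operators are local, so $U_\infty=U_0$ outside the support of $\Phi(U_0)$.

For (2), take $s=2$, a small fixed $r$, and $U_0=U+\chi(U'-U)$, where $\chi$ is a cutoff of Gevrey class $2$. Then $e_0\to0$ as $U'\to U$, and $\Phi(U_0)$ vanishes near $\partial A$.

For (1), take $s=1$. Embed $S$ and its cover analytically in Euclidean spaces, and extend the metric and the immersion to compactly supported smooth objects. Truncate their Fourier transforms smoothly at frequency $1/t$, and call the restriction of the result $U^t$. Then $U^t-U=O(t^l)$ in every $C^k$ and for every $l$. By Bernstein's inequality, each derivative of $U^t$ is bounded in $\|\cdot\|_{ct}$ for a fixed $c>0$. Now take $r=t^2$ and split the series defining the norm at $|\alpha|=l$. This gives $\|\Phi(U^t)\|_r=O(t^l)$ for every $l$. Also $\|1/\Pi(U^t)\|_r$ is bounded, because $\Pi(U^t)$ stays away from zero on a complex neighbourhood of width comparable to $t$. So \eqref{eq:newton} gives analytic families that converge to $U$ in $C^\infty$.

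In both cases regularity is retained, since it is an open condition. \qed

\subsection{Proof of Theorem \ref{thm:covers}}\label{sec:pfcovers}

We need three lemmas, which construct caps, join them by necks, and round off the resulting creases. Let $D$ be the closed unit disc. Let $X^0$ be a rotationally symmetric conformal parametrization by $D$ of the part $x_3\ge0$ of the unit sphere centred at $(0,0,\frac12)$. This cap has angular radius $2\pi/3$.

\begin{lemma}\label{lem:caps}
For every $n\ge2$ there is an analytic, separated and regular family $(g;X_1,\dots,X_n)$ on $D$ with the following properties. Each $X_j$ is as $C^2$-close to $X^0$ as we wish, maps $\partial D$ into the plane $x_3=0$, and carries $z\mapsto-z$ to the half-turn about the vertical axis.
\end{lemma}

\begin{proof}
\emph{Step 1: a boundary value problem.} All metrics and scalar functions are taken invariant under $z\mapsto-z$. Let $g_\alpha$ be the metric on $D$ of the round cap of radius $\alpha$, with $\alpha$ near $2\pi/3$. For $g$ near $g_\alpha$ and $f$ near $\frac12$ put
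\[
P=\sqrt{2f-|\nabla f|^2},\qquad\II=(g-\nabla^2f)/P.
\]
On $\partial D$ let $T$ be the unit tangent, $\nu$ the outer conormal and $\kappa$ the geodesic curvature. Put $a=\II(T,T)$ and $b=\II(T,\nu)$. Consider the problem
\begin{equation}\label{eq:bvp}
\det\nolimits_g\II=K\ \text{ in }D,\qquad\frac{\kappa P-af_\nu}{\sqrt{\kappa^2+a^2}}=\cos\alpha\ \text{ on }\partial D .
\end{equation}
The first equation is Darboux's. It implies the Codazzi equations and yields an isometric immersion $X=\nabla f+P\mathbf n$ with $|X|^2=2f$, see \cite{HH}. The second says that $X\cdot B$ is constant, where $B$ is the binormal of the boundary curve. Its derivative is, up to sign, the torsion times the component of $X$ along the principal normal. That component is nonzero, so the boundary is planar. The symmetry $z\mapsto-z$ is realized by a half-turn preserving the boundary plane. Hence a rigid motion puts $X$ in the position required by the lemma.

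For $g=g_\alpha$ the constant $f=\frac12$ solves \eqref{eq:bvp}. With primes denoting arclength derivatives, the linearization there is
\[
\varphi\longmapsto\Big(-(\Delta+2)\varphi,\ \ \sin^3\!\alpha\,\big[\kappa\varphi''-\varphi_\nu+\kappa(2+\kappa^2)\varphi\big]\Big),\qquad\kappa=\cot\alpha\ne0 .
\]
This is Fredholm of index zero from $C^{4,1/2}(D)$ to $C^{2,1/2}(D)\times C^{2,1/2}(\partial D)$. Indeed, up to constant factors it is a compact perturbation of $\varphi\mapsto(\Delta\varphi,\varphi''-\varphi)$. In polar coordinates $(\vartheta,\theta)$ on the sphere, the regular separated solutions of $(\Delta+2)\varphi=0$ are
\[
\varphi_k=\tan^k(\vartheta/2)(k+\cos\vartheta)e^{\pm ik\theta},\qquad k\ge0.
\]
The boundary operator sends $\varphi_k$ to
\[
(1-k^2)(1+k\cos\alpha)\tan^k(\alpha/2)e^{\pm ik\theta}.
\]
Only even $k$ occur. At $\alpha=2\pi/3$ this multiplier vanishes only for $k=2$, and there it has a simple zero in $\alpha$.

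By Lyapunov--Schmidt reduction with the $O(2)$ symmetry, as in \cite{CR}, the nearby solutions with $g=g_\alpha$ correspond to the roots of $\zeta(\alpha-A(|\zeta|^2))=0$. Here $\zeta\in\mathbb C$ is the amplitude of $\varphi_2$ and $A$ is analytic. Let $\II_\zeta$ be the form obtained for $\alpha=A(|\zeta|^2)$. Its derivative at $\zeta=0$ is $-\operatorname{Re}\zeta(\nabla^2\varphi_2+\varphi_2g)$. This is a nonzero trace-free Codazzi tensor of angular mode $2$, hence the real part of a constant multiple of $\zeta\,dz^2$. Consequently
\begin{equation}\label{eq:distinct}
\II_\zeta(z)\ne\II_{\zeta'}(z)\quad\text{for all $z\in D$ and all small }\zeta\ne\zeta'.
\end{equation}

For small $\zeta\ne0$ the form $\II_\zeta$ has infinitely many angular Fourier modes. To see this, note that the vanishing of the torsion reads $b(\kappa^2+a^2)=\pm\kappa a'$. If $a$ and $b$ were trigonometric polynomials, comparing degrees would make $a$ constant. This contradicts the first order term just computed.

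\smallskip\noindent\emph{Step 2: many nondegenerate solutions.} If $A$ is not constant, let $\mathcal Z$ be a small circle $|\zeta|=s$ with $A'(s^2)\ne0$. Otherwise let $\mathcal Z$ be a small punctured disc. In either case $\mathcal Z$ is a manifold of solutions for one fixed $\alpha$, and its tangent space is the kernel of the linearization. For a symmetric tensor $\gamma$ supported in the interior put
\[
\mathcal E_\gamma(\zeta)=\int_D\langle\cof\II_\zeta,\gamma\rangle\,dA .
\]
We claim that $d\mathcal E_\gamma=0$ at $\zeta\in\mathcal Z$ whenever the linearized problem with metric variation $\gamma$ is solvable there.

Indeed, a solution gives a field $Y$ with $2dX\cdot dY=\gamma$ and $Y\cdot e_3=0$ on $\partial D$. A tangent vector to $\mathcal Z$ gives an infinitesimal bending $d\dot X=W\times dX$ that also keeps the boundary horizontal. On $\partial D$, therefore, $W$ lies in the span of $T$ and $e_3$, while $Y'$ is orthogonal to both. By Stokes' theorem $\int_D\sum_idW_i\wedge dY_i=0$. Since $dW$ is $\dot\II$ rotated by a right angle, the integrand is $\pm\frac12\langle\cof\dot\II,\gamma\rangle dA$. This proves the claim.

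The map $\gamma\mapsto d\mathcal E_\gamma(\zeta)$ is onto $T^*_\zeta\mathcal Z$, and the cokernel has dimension $\dim\mathcal Z$. So this map identifies the cokernel with $T^*_\zeta\mathcal Z$. The reduced equation for the metric $g_\alpha+\eps\gamma$ is thus $d\mathcal E_\gamma+O(\eps)=0$. For small $\eps\ne0$, each nondegenerate critical point of $\mathcal E_\gamma$ gives a solution of \eqref{eq:bvp} with invertible linearization.

By Step 1 and reflection symmetry, there are $N\ge\max(n,3)$ and $\gamma_1$ of angular mode $2N$ such that $\mathcal E_{\gamma_1}(se^{i\phi})=\psi(s)\cos N\phi$ with $\psi\not\equiv0$. On a circle this gives at least $n$ nondegenerate critical points. In the disc case $\psi$ is analytic and $O(s^N)$. Take $\gamma_0=\chi g_\alpha$ with a radial bump $\chi\ge0$. Since $\det\II_\zeta=1$, the function $\psi_0(s)=\mathcal E_{\gamma_0}(s)$ has $\psi_0'(0)=0$ and $\psi_0''(0)>0$. So $\psi'/\psi_0'$ is not constant. Choose a small $s$ at which $\psi$ and $(\psi'/\psi_0')'$ are nonzero, and put $\gamma=\gamma_1-(\psi'/\psi_0')(s)\gamma_0$. Then the $N$ points $se^{2\pi il/N}$ are nondegenerate critical points.

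We now have $n$ solutions for one metric, and they persist under small changes of the metric. Two positive definite binary forms with equal determinants have a common complex null vector only if they are equal. So the family is separated, by \eqref{eq:distinct}. We perturb $g$ to an analytic metric, and the family becomes analytic by (M).

\smallskip\noindent\emph{Step 3: regularity.} Fix an interior point $z\ne0$ and a nonzero $p\in\cJ$. We claim that the map from $g$ to the values at $z$ of the free variables occurring in $p$ is a submersion. Let $\ell$ be a linear form that annihilates the image of its differential. On variations $(\gamma;Y_1,\dots,Y_n)$ of the family we can write $\ell=\ell_0(\gamma)+\sum\ell_j(Y_j)$. The $\ell_j$ are distributions supported at $z$, and for $j\ge1$ they vanish on infinitesimal rigid motions.

For $\gamma$ supported in a small disc $V$ about $z$, and extended symmetrically, let $Y_j[\gamma]$ be the resulting variation of $X_j$. Define distributions on $V$ by $\sigma_j(\gamma)=\ell_j(Y_j[\gamma])$. Our assumption and uniqueness for the linearized problem give
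\begin{equation}\label{eq:dual}
\sum_j\sigma_j=-\ell_0,\qquad\sigma_j(2dX_j\cdot dY)=\ell_j(Y)\quad\text{for }Y\in C_c^\infty(V,\R^3).
\end{equation}
So $\sigma$ is a stress on $V\setminus\{z\}$. By Lemma \ref{lem:sep} it agrees there with a smooth stress on $V$. After subtracting the latter, we may assume that $\sigma$ is supported at $z$ and still satisfies \eqref{eq:dual}. It follows that $\ell$ vanishes on every local variation with $2dX_j\cdot dY_j=\gamma$ for all $j$. Such variations move the free variables arbitrarily, so $\ell=0$ and the claim holds.

Hence $p(z)\ne0$ for some nearby metric, which we may again take analytic. By (M) and Proposition \ref{prop:reg}(2), the family is analytic and regular on a neighbourhood of $D$.
\end{proof}

Consider a metric doubled across a boundary circle, with geodesic coordinates $(x,y)$ in which the circle is $x=0$. Suppose that two analytic isometric immersions of the closed halves agree on this circle. We call the result a \emph{crease}, and we call it \emph{monotone} if $h_{yy}$ is nonzero and has the same sign on both sides. Equivalently, the component of $\partial_xX$ along the binormal of the curve $X(0,\cdot)$ keeps a strict sign. For example, a cap of Lemma \ref{lem:caps} and its reflection in $x_3=0$ meet in a monotone crease.

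\begin{lemma}\label{lem:neck}
There is $\eta>0$ with the following property. Let $g$ be an analytic metric in normal coordinates $z$ near $0$. Let $X^\pm$ be analytic isometric immersions with $X^\pm(z)=(z,0)+O(|z|^2)$, such that the Hessians of $\pm X^\pm_3$ at $0$ are within $\eta$ of the identity. For every small $R$ and all small $\eps$, there are analytic, strictly convex isometric immersions $X^\pm_\eps$ of $\{\eps\le|z|\le R\}$ that meet along $|z|=\eps$ in a monotone crease and together form an embedded annulus. As $\eps\to0$ they converge uniformly to $X^\pm$, and they converge on a fixed complex neighbourhood of $\{R/4\le|z|\le R/2\}$.
\end{lemma}

\begin{proof}
Put $z=\eps\xi$, with polar coordinates $(r,\theta)$ for $\xi$. Use the rescaled metric $g^\eps$, whose coefficients are $g(\eps\xi)$. We seek the heights in the form $\pm\eps^2w_\pm(\xi)$, where
\[
w_\pm=w^0_\pm+u_\pm,\qquad w_\pm^0=\pm\eps^{-2}X_3^\pm(\eps\xi)-\tfrac12 .
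\]
The metric $\hat g_\pm=g^\eps-\eps^2dw_\pm^2$ is flat exactly when Darboux's equation holds:
\begin{equation}\label{eq:n1}
\det\nabla^2w_\pm=K(\eps\xi)(1-\eps^2|\nabla w_\pm|^2).
\end{equation}
On $r=1$ we impose
\begin{equation}\label{eq:n2}
w_++w_-=0,\qquad a(w_+)=a(w_-),\qquad\text{where }a(w)=\frac{\nabla^2w(T,T)}{\sqrt{1-\eps^2|\nabla w|^2}} .
\end{equation}
The two boundary curves then have the same speed, the same height, and the same curvature $\sqrt{\kappa^2+\eps^2a^2}$. So their horizontal projections have the same line element $d\hat s$ and the same curvature $\hat\kappa$, which is near $1$. Finally we require the projection to close up:
\begin{equation}\label{eq:n3}
\eps^{-2}\Big(\oint\hat\kappa\,d\hat s-2\pi,\ \oint e^{i\int\hat\kappa\,d\hat s}\,d\hat s\Big)=0,
\end{equation}
computed for $\hat g_+$. This holds when $u_+=0$.

The model for $w^0_\pm$ is $(r^2-1)/2$ on the Euclidean plane. Put $\cW=\partial_r+\partial_\theta^2$. At the model, $\cW$ is the linearization of $a$. Moreover, the variation $-2r\,dr\,du$ of the Euclidean metric leaves $d\hat s$ unchanged and changes $\hat\kappa\,d\hat s$ by $\cW u\,d\theta$. So the model linearization of \eqref{eq:n1}--\eqref{eq:n3} prescribes
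\[
\Delta u_\pm\ \text{ on }r\ge1,\qquad u_++u_-\ \text{ and }\ \cW(u_+-u_-)\ \text{ on }r=1,
\]
together with the Fourier modes $0,\pm1$ of $\cW u_+$.

Measure $u_\pm$ in the scale-invariant $C^{4,1/2}$ norm with weight $r^{3/2}$, and $\Delta u_\pm$ in $C^{2,1/2}$ with weight $r^{-1/2}$. The model operator has a bounded right inverse. Indeed, $\Delta$ has one because $3/2$ is not an integer, and the boundary data can then be corrected by harmonic functions. For $|k|\ge2$ we use $r^{-|k|}e^{ik\theta}$, on which $\cW$ acts at $r=1$ as $-|k|-k^2$. For $|k|\le1$ we use the pairs $1,\log r$ and $re^{\pm i\theta},r^{-1}e^{\pm i\theta}$, which allow $u$ and $\cW u$ to be prescribed independently.

On $r\le4R/\eps$ the Hessian of $w^0_\pm$ differs from the identity by $O(\eta)+o_R(1)$, the Christoffel symbols are $O(\eps^2r)$, and $\nabla^2u=O(r^{-1/2}\|u\|)$. Multiply the difference between \eqref{eq:n1} and its model by a cutoff that equals $1$ for $r\le2R/\eps$ and vanishes for $r\ge3R/\eps$. The full system is then the model operator plus a remainder. Uniformly in $\eps$, the remainder has size $O(\eta)+o_R(1)$ at $u=0$, and Lipschitz constant $O(\eta+\|u\|)+o_R(1)$. The contraction principle gives a small solution. It is analytic on $1\le r<2R/\eps$ by (M).

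By \eqref{eq:n3} both flat metrics have single-valued developing maps $\psi_\pm$, which can be made to agree on $r=1$. Put $X_\eps^\pm=(\eps\psi_\pm,\pm\eps^2w_\pm)$. In scale-invariant norms $\hat g_\pm$ differs from the Euclidean metric by $O(\eps^2r^2)$, and from its value at $u=0$ by $O(\eps^2r^{3/2})$. So, suitably normalized, $d\psi_\pm$ is close to the identity and within $O(\eps^{1/2})$ of its unperturbed value. This gives convergence, and the interior bounds in (M) extend it to a complex neighbourhood.

The functions $w_\pm\circ\psi_\pm^{-1}$ have positive radial derivative, and their sum vanishes on the common, nearly circular boundary. Hence the two graphs meet only there. They are strictly convex because $\nabla^2w_\pm$ is near the identity. They bend to opposite sides while $x$ runs in opposite radial directions on them, so the crease is monotone.
\end{proof}

\begin{lemma}\label{lem:round}
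Consider a family near a circle $x=0$, in geodesic coordinates, that is regular for $x\ne0$ and embeds the circle in each sheet. Suppose that either every sheet has a monotone crease along the circle, or the family is analytic across it and $h_{j,yy}\ne0$. Then, for every small $x_0$, the family can be changed in $|x|<x_0$ to a smooth regular family. The new maps are arbitrarily close to the old ones in $C^0$, and they embed $\{|x|\le2x_0\}$.
\end{lemma}

\begin{proof}
For a metric $dx^2+G^2dy^2$ put $\kappa=G_x/G$, $e_1=\partial_x$ and $e_2=G^{-1}\partial_y$. For each sheet put $a=\II(e_2,e_2)$ and $b=\II(e_1,e_2)$, with the normal chosen so that $a>0$. Let $v=a^2+\kappa^2$ be the squared curvature of the curves $x=\mathrm{const}$. The Gauss--Codazzi equations are equivalent to
\begin{equation}\label{eq:ck}
v_x=\frac{2ab_y}{G}+2\kappa(b^2-v),\qquad b_x=\frac1G\,\partial_y\Big(\frac{K+b^2}{a}\Big)-2\kappa b,\qquad a=\sqrt{v-\kappa^2}.
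\end{equation}

In the creased case $G=\bar G(|x|,y)$. Replace $|x|$ by a smooth convex function $\phi_\delta(x)$ that equals $|x|$ for $|x|\ge\delta$. Since $|\phi_\delta'|\le1$, the quantity $v-\kappa^2$ stays away from zero on a thin complex strip in $y$, provided $|x|$ is small and $v$ is near its value on the crease. Also $|K|\le C(1+\phi_\delta'')$ and $\int\phi_\delta''=2$.

Use the unknowns $(v,\lambda b)$ in the scale of bounded holomorphic periodic functions on strips. Then \eqref{eq:ck} satisfies the bounds of (N) with constant
\[
\omega(x)=C\lambda\phi_\delta''(x)+C_\lambda,
\]
where $C$ does not depend on $\lambda$ or $\delta$. Take $\int\omega\,dx$ as the time variable, and choose first $\lambda$ and then $x_0$ small. The total time over $|x|\le2x_0$ is then as small as we like. So \eqref{eq:ck} can be solved on this whole interval, starting at any of its points, with a small loss of strip width and uniformly in $\delta$. The same is true in the uncreased case, where $G$ is left unchanged.

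Start from the given data at $x=-2x_0$. The solution is the given one up to $x=-\delta$, so the immersions furnished by Bonnet's theorem are periodic in $y$. Their frames solve linear equations in $y$ with bounded coefficients, so $\partial_xX_j$ is bounded on a strip. Hence $X_j(\delta,\cdot)$ converges on that strip to the crease curve as $\delta\to0$. A curve, its geodesic curvature and the sign of $a$ determine $a$ and $b$. Because the crease is monotone, the Cauchy data at $x=\delta$ converge to those of the given family on the side $x>0$. Applying (N) also in complex $x$-directions, we get convergence on a complex neighbourhood of $\{x_0/2\le x\le x_0\}$.

Let $T$ and $B$ be the tangent and binormal of the original curve $X_j(0,\cdot)$. As $x_0\to0$, all the curves $X_j(x,\cdot)$ approach it in $C^2$. Thus $\partial_yX_j$ is nearly parallel to $T$, while the unit vector $\partial_xX_j$ is nearly orthogonal to $T$ and has a $B$-component of fixed sign bounded away from zero. So $X_j$ embeds $\{|x|\le2x_0\}$ for small $x_0$.

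Fix a small $\delta$. It remains to obtain regularity. At any point $z=(x_*,y_*)$ we can vary freely any finite jet of $G$ and any finite $y$-jets of the $a_j,b_j$, while keeping the immersions periodic. To do so, add to $G$ a polynomial in $x$ with trigonometric coefficients. Add to the curve $X_j(x_*,\cdot)$ a trigonometric polynomial that gives it the jet dictated by the frame equations. Correct its length to $\oint G\,dy$ by another such polynomial, vanishing to higher order at $y_*$. Then reparametrize it from $y_*$ to have speed $G$, and solve \eqref{eq:ck}.

Every metric has geodesic coordinates. So if we also allow small changes of the chart, we obtain a finite-dimensional deformation whose jets at $z$ map submersively to the free variables occurring in $p_1,p_2,p_3$ of Proposition \ref{prop:reg}. The same deformation works at nearby points, so finitely many of them suffice for $|x|\le x_0$. We combine them by adding their increments of $G$, of the chart and of the curves $X_j(0,\cdot)$, and then restoring lengths and parametrizations.

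In the product of the parameter space with the annulus, the set $p_1=p_2=p_3=0$ now has codimension at least $3$. Its projection to the parameter space has measure zero. Hence there are arbitrarily small parameters for which the family is regular on all of $|x|\le x_0$. On the two annuli $x_0/2\le|x|\le x_0$ this family is analytic and close to the original one, and we join them by Theorem \ref{thm:approx}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
Add the trivial cover to the list, and let $n$ be the sum of the degrees. Label the fibre over each vertex by $1,\dots,n$. Orient $\cG$ so that it has no source and no sink, for instance by joining all its vertices to a new one and following an Euler circuit. The union of the covers is described by a permutation $\pi_e$ of the labels for each oriented edge $e$.

\smallskip\noindent\emph{Stars.} Take the caps of Lemma \ref{lem:caps}. A \emph{bead} of label $j$ is a copy of the union of $X_j(D)$ and its reflection in $x_3=0$. Its two poles lie on its axis, at a distance $\ell_j$ close to $3$, and their tangent planes are perpendicular to the axis. Two caps are \emph{in contact at $z\in D$} if their parametrizations have the same $1$-jet at $z$ and they lie on opposite sides of the tangent plane. Beads of any labels in contact at their poles form a straight chain, along which the frame $dX(0)$ is constant.

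Let $q\in D$ be a point of polar angle $75^\circ$. From one bead, start a chain at each pole. Put a second bead in contact with the first at $q$, and start a third chain from the pole of its other cap. We call this a \emph{star}.

Distinct beads of a star meet only at their contacts. For round caps this can be read off from the centres of the unit spheres, which lie in a plane. The two polar chains have centres $(0,k)$ with $k=\dots,-4,-3,-1,0,2,3,\dots$. The third has centres
\[
2(\sin75^\circ,\cos75^\circ)+t\,(\tfrac12,-\tfrac{\sqrt3}2),\qquad t=0,1,3,4,\dots.
\]
Apart from the contact at $q$, all distances between the two lists exceed $2$. The property persists for caps near $X^0$, because they are strictly convex and the three arms diverge.

Call an arm positive if its frame, followed by its outward direction, is right-handed. The two polar arms have opposite signs. So for each vertex of $\cG$ we can choose the star or its mirror image, and match the positive arms with the outgoing edges. At the lift of the vertex with label $j$ use beads of label $j$. On each outgoing arm $e$, change the label to $\pi_e(j)$ at the first polar contact.

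At each contact apply Lemma \ref{lem:neck} to all $n$ sheets, with common values of $R$ and $\eps$. Join the result to the original caps by Theorem \ref{thm:approx}(2). On either side of a neck, the new analytic family is separated and regular near $|z|=R/4$. Orient the normals so that the $\II_j$ are positive. Separation fails only where $\II_i=\II_j$ for some $i\ne j$. The tensor $\II_i-\II_j$ is Codazzi, and it is trace-free with respect to $\II_i+\II_j$. It therefore solves a first order elliptic system in two unknowns, and its zeros are isolated \cite{Ve}. By Proposition \ref{prop:reg}(2), the family is regular except at finitely many points.

Now apply Lemma \ref{lem:round}, in disjoint collars, to the circles $|z|=\mathrm{const}$ through these points, to the creases of the necks, and to the creases of the beads. Only finitely many different local configurations occur. The stars thus become smooth embedded surfaces with eventually periodic arms, and the $n$ stars over each vertex form a regular family.

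\smallskip\noindent\emph{Bending the arms.} Fix an annulus in $D$ around the pole that was untouched by these changes. Apply Theorem \ref{thm:approx}(2) on it with $U'=(g;\tau_1X_1,\dots,\tau_nX_n)$, where the $\tau_j$ are rigid motions near the identity. This lets us change the relative position of the two ends of a bead by any small rigid motion, \emph{independently in each sheet}. The sheets remain mutually isometric and regular.

Draw the disjoint union of the covering graphs in $\R^3$, with smooth edges that leave each vertex as straight segments parallel to the arms of its star. Give each edge a normal framing that matches the frames of the arms at its two ends. This is possible because a positive arm is joined to a negative one. By lengthening the edges, arrange that the lift of $e$ arriving with label $j$ has length $\lambda_e\ell_j$. Here the $\lambda_e$ are any sufficiently large integers.

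Dilate the drawing by a large integer $L$. Put a fixed compact part of the appropriate star at each vertex. Put $\lambda_eL$ beads along each lift of $e$, with their poles and frames following the framed edge. The mismatches in position at the two ends are bounded, and we spread them evenly along the edge. Consecutive frames then differ from those of a straight chain by rigid motions of size $O(1/L)$. For large $L$ the previous paragraph realizes these motions, and we obtain a smooth regular family over $S$.

The resulting surfaces are embedded when $L$ is large. Portions of bounded size converge smoothly to portions of stars or straight chains. Beads that are far apart along the graph are far apart in space, because the drawing is bi-Lipschitz.

\smallskip\noindent\emph{Distinguishing the covers.} The tube of $S$ along $e$ consists of $\lambda_eL$ annuli. Each has diameter at most $C$, and its boundary circles are at distance at least $c$. For large $L$ these constants do not depend on $L$ or on the $\lambda_e$. Choose the $\lambda_e$ so that the intervals $[c\lambda_e,C\lambda_e]$ are disjoint. Along a subsequence, $L^{-1}M_i$ converges in the Gromov--Hausdorff sense to the graph $\cG_i$, in which all lifts of $e$ have a common length lying in $[c\lambda_e,C\lambda_e]$.

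An isometry between two such graphs maps vertices to vertices and lifts of $e$ to lifts of $e$. Since $\cG$ is simple, a vertex is determined by its edges, so the isometry is an isomorphism of covers. Hence (2) holds for a suitable large $L$.

Finally, give $S$ a compatible analytic structure and apply Theorem \ref{thm:approx}(1). Being embedded and being non-isometric are both preserved by small perturbations.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:iso} and \ref{thm:group}}\label{sec:pfapp}

Connected simple cubic graphs exist in every rank at least $3$, and $\Gamma=\mathrm{GL}_3(\mathbb F_2)$ has two generators. Choose $t$ with $2^t\ge m$, and choose $\cG$ so that $\pi_1(\cG)$ maps onto $\Gamma^t$. Let each factor act either on the points or on the lines of the Fano plane. This gives $2^t$ transitive actions of $\Gamma^t$ with pairwise non-conjugate stabilizers, and so $2^t$ non-isomorphic connected covers of $\cG$.

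Theorem \ref{thm:covers} realizes the induced covers of $S(\cG)$ as pairwise non-isometric analytic surfaces embedded in $\R^3$. Tensor products of the incidence matrix, its transpose and the identity give invertible operators satisfying \eqref{eq:int} between any two of them. So they are isospectral. For $t=1$ take $\cG=K_4$. Then $S(\cG)$ has genus $3$, and its seven-sheeted covers have genus $15$. This proves Theorem \ref{thm:iso}.

For Theorem \ref{thm:group}, write the group as a quotient of some $\pi_1(\cG)$, and apply Theorem \ref{thm:covers} to the corresponding normal cover. The deck transformations act freely and isometrically. If a nontrivial one agreed on an open set with an isometry of $\R^3$, then two sheets $i,j$ would satisfy $h_i=\pm h_j$ on a disc. By the Cauchy--Kovalevskaya theorem, the first two equations of \eqref{eq:stress} have a nonzero local analytic solution $\sigma_i$. Taking $\sigma_j=-\sigma_i$ and all other components zero gives a nonzero stress, which contradicts regularity. \qed

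\end{document}
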